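\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{statement}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\B{{\mathbf B}}
\def\bi{{\mathbf i}}
\def\bj{{\mathbf j}}
\def\cL{{\mathcal L}}
\def\cI{{\mathcal I}}
\def\Sh{{\rm Sh}}
\def\ev{{\rm ev}}
\def\vol{{\rm vol}}
\newcommand\ip[1]{\langle #1\rangle}

\begin{document}

\title{Total positivity in Kac--Moody groups: paths and forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
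We classify the totally nonnegative points of the maximal pro-unipotent
subgroup of every symmetric Kac--Moody group whose diagram has no simple
and no double bond. They are exactly the ordered exponentials of monotone
paths, and the path is unique up to commutation of non-adjacent
generators. This is an Edrei--Thoma theorem in indefinite type. It also
determines the boundary of the branching graph of the corresponding
quiver Hecke algebras.

The path is recovered from the point by a form of Bernstein
approximation. The required inequalities come from trees in the universal
cover of the diagram.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A point of a unipotent Kac--Moody group is {\it totally nonnegative} if
every element of the dual canonical basis is nonnegative on it.

\subsection{Total positivity in Kac--Moody groups}
Let $(a_{ij})_{i,j\in I}$ be a symmetric generalized Cartan matrix. Put
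$m_{ij}=-a_{ij}$ for $i\ne j$ and $m_{ii}=0$, and write $i\sim j$ if
$m_{ij}>0$. Let $\mathfrak n$ be the real Lie algebra with generators
$e_i$ and relations $({\rm ad}\,e_i)^{m_{ij}+1}e_j=0$. Let $U$ be the
pro-unipotent group of its completion, and let $U_{\ge0}$ be the set of
totally nonnegative points. This is a closed semigroup containing the
Chevalley generators $\exp(ae_i)$ for $a\ge0$. Our goal is to list its
elements.

We do so when the Cartan matrix is {\it thick}, meaning that every
$m_{ij}$ is either $0$ or at least $3$. A connected thick matrix of rank
at least two is of indefinite type, and all symmetric indefinite matrices
of rank two are thick.

\subsection{Finite type and loop groups}
In finite type, $U_{\ge0}$ consists of finite products of Chevalley
generators. This is due to Whitney and Loewner \cite{Wh,Lo} for $GL_n$
and to Lusztig \cite{Lu1} in general. The theory of finite products
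extends to minimal Kac--Moody groups and their flag varieties
\cite{Lu3,BH}.

In a completed group there are many more totally nonnegative points. The
model result is the theorem of Edrei and Thoma \cite{E,Th}: a power
series with constant term $1$ has a totally nonnegative Toeplitz matrix
exactly when it equals $e^{ct}\prod_k(1+\alpha_kt)/(1-\beta_kt)$, with
summable nonnegative parameters. Lam and Pylyavskyy \cite{LP,LP2} studied
the same problem for the loop group $GL_n(\R((t)))$, defining positivity
by minors. They factored out whirls, curls and limits of products of
Chevalley generators, which leaves a ``regular'' factor. They asked about
other Lie types, and about the asymptotic representation theory behind
their semigroup. We are not aware of an earlier classification in any
indefinite type. There the group has exponential growth, and it has no
loop parameter to which complex analysis could be applied.

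\subsection{Monotone paths}
A {\it path} is a Lipschitz map $\gamma:[0,L]\to\R^I$ with $\gamma(0)=0$
and nondecreasing coordinates, taken up to reparametrization. Its
{\it length} is $\sum_i\gamma_i(L)$. Its ordered exponential \cite{Ch} is
$$
E(\gamma)=\sum_{n\ge0}\ \sum_{i_1,\dots,i_n}
\Big(\int_{s_1<\dots<s_n}d\gamma_{i_1}(s_1)\cdots d\gamma_{i_n}(s_n)\Big)
e_{i_1}\cdots e_{i_n}\ \in U .
$$
Finite staircases give finite products of Chevalley generators. Two paths
are {\it equivalent} if they have the same endpoint, and the same
projection to the $(i,j)$-plane whenever $i\sim j$. Our main result is
Theorem \ref{T:main}.

\begin{statement}[Classification]
For a thick Cartan matrix, $E$ is an isomorphism of topological
semigroups from the equivalence classes of paths, under concatenation,
onto $U_{\ge0}$.
\end{statement}

So finite products of Chevalley generators are dense in $U_{\ge0}$, and
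no further generators are needed. In rank two, $U_{\ge0}$ is the space of
monotone plane curves for every $m_{12}\ge3$.

\subsection{Loops}
Each pair $i\sim j$ gives a homomorphism $U\to GL_2(\R((t)))$, which
sends $e_i,e_j$ to the two affine Chevalley generators and kills the
others. These homomorphisms have a very large common kernel. Even so,
Theorem \ref{T:main} also gives the following.

\begin{statement}[Determination by loops]
For a connected thick Cartan matrix of rank at least two, a point of
$U_{\ge0}$ is determined by its images in $GL_2(\R((t)))$.
\end{statement}

\subsection{Asymptotic representation theory}
Thoma's theorem describes the extreme harmonic functions on Young's
lattice \cite{VK,BO}. The simple modules of the quiver Hecke algebras
\cite{KL,Ro} form a similar graph under induction. In Section
\ref{S:harm} we deduce:

\begin{statement}[Boundary]
For a thick Cartan matrix, the extreme harmonic functions on this graph
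correspond bijectively to the equivalence classes of paths of length one.
\end{statement}

For a free Lie algebra the corresponding graph is the graph of words.
Its boundary was found by Choi and Evans \cite{CE} and by Gerstenberg
\cite{Ge}, using exchangeable orders. That method requires every word to
be a nonnegative function. Once the Serre relations are imposed, most
words are not functions on $U$ at all.

\subsection{Forests, Bernstein bases and dressing}
In place of words we use oriented forests which can be immersed in the
diagram. In Section \ref{S:tnn} we show that they give nonnegative
functions. The argument is hyperbolic localization \cite{Lu2,Br} along
iterated abelian covers, in the manner of Weist \cite{We}; compare also
\cite{Web}.

In Sections \ref{S:arms} and \ref{S:edge} we attach long arms to the
vertices of a forest and expand each arm in a Bernstein basis. This
assigns a random position to each vertex. Bernstein bases of Chebyshev
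systems, and their dimension elevation, are standard in approximation
theory \cite{Ma,AH}. Here they have to be constructed before any curve is
known to exist. In Section \ref{S:forests} we show that the positions lie
along a path which gives the correct values to forests.

Section \ref{S:dress} passes from forests to all functions on $U$, using
the action of the lower Chevalley generators. On paths this action is
the geometric form of Littelmann's root operators, see \cite{BBO}.

\subsection{Future directions}
Our proof uses thickness in an essential way. It does not cover diagrams
with simple or double bonds, such as the affine diagrams or $E_{10}$. We
return to these in Section \ref{S:prob}.

\section{The totally nonnegative part}\label{S:tnn}

\subsection{Words and paths}
We call the elements of $I$ {\it colors}. Let $\Sh$ be the shuffle
algebra, with basis $x_\bi$ indexed by words $\bi$ in $I$. The coordinate
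ring $A$ of $U$ is the graded dual of the enveloping algebra of
$\mathfrak n$. It is the Hopf subalgebra of $\Sh$ which annihilates the
Serre ideal. A point $X\in U$ is an algebra homomorphism $f\mapsto f(X)$
from $A$ to $\R$.

A path defines an algebra homomorphism $f\mapsto f(\gamma)$ on all of
$\Sh$, sending $x_\bi$ to the iterated integral above. Its restriction to
$A$ is $E(\gamma)$, and $E$ turns concatenation into multiplication.

\begin{lemma}\label{L:dense}
If $f\in\Sh$ vanishes on every path, then $f=0$.
\end{lemma}
\begin{proof}
Evaluate $f$ on the staircase with steps $t_1,\dots,t_n$ in the
directions $i_1,\dots,i_n$. The coefficient of $t_1\cdots t_n$ is the
coefficient of $x_{i_1\cdots i_n}$ in $f$.
\end{proof}

For a finite poset $P$ with a coloring $c:P\to I$, let $x_P\in\Sh$ be the
sum of the words of colors of its linear extensions. Then $x_P(\gamma)$
is the integral of $\prod_v d\gamma_{c(v)}(s_v)$ over all
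order-preserving maps $s:P\to[0,L]$.

\subsection{The dual canonical basis}
Let $\B\subset A$ be the dual canonical basis at $q=1$, and let $A_+$ be
the cone which it spans. We use the following known facts.

\begin{itemize}
\item[(B1)] \cite{Lu2} Orient the diagram, and let $Z$ be the space of
representations of the resulting quiver on an $I$-graded complex vector
space. For a word $\bi$, let $Z_\bi$ be the smooth variety of
representations with a stable complete flag of type $\bi$. Let $\cL_\bi$
be the direct image of the constant sheaf under the proper map
$Z_\bi\to Z$. It is a sum of shifted simple perverse sheaves. The
elements of $\B$ correspond to the simple sheaves which occur, and the
coefficient of $x_\bi$ in $b\in\B$ is the total multiplicity of the
corresponding sheaf in $\cL_\bi$. The product and coproduct have
nonnegative structure constants in $\B$.

\item[(B2)] \cite{VV,Ro} The elements of $\B$ are the characters of the
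simple graded modules of the complex quiver Hecke algebras with
parameters $\pm(u-v)^{m_{ij}}$. So the character of any
finite-dimensional graded module lies in $A_+$.

\item[(B3)] \cite{KR} Suppose the diagram has only simple bonds. Let
$\bi$ be a word in which any two occurrences of a letter are separated by
at least two occurrences of its neighbors. Then the sum of the words in
the commutation class of $\bi$ is the character of a simple module.

\item[(B4)] \cite{KK} For $\lambda\in\Z_{\ge0}^I$ define operators on
$\Sh$ by
$$
D_j\,x_{i_1\cdots i_n}=\sum_{r=0}^n\Big(\lambda_j-\sum_{s>r}a_{ji_s}\Big)
x_{i_1\cdots i_r\,j\,i_{r+1}\cdots i_n}.
$$
Let $A_\lambda$ be the smallest subspace which contains $1$ and is stable
under all $D_j$. It is spanned by a subset of $\B$. Each $D_j$ is locally
nilpotent on $A_\lambda$ and preserves $A_\lambda\cap A_+$. Every finite
subset of $\B$ lies in some $A_\lambda$.
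\end{itemize}

In (B4), $A_\lambda$ is the integrable module of highest weight
$\lambda$, realized by characters of cyclotomic modules, and $D_j$ comes
from the exact induction functor. We read words in the order opposite to
that of \cite{KK}; reversal preserves $\B$.

Let $U_{>0}$ be the set of $X$ with $b(X)>0$ for all $b\in\B$. Let
$\ell_\varepsilon$ be the straight path from $0$ to
$(\varepsilon,\dots,\varepsilon)$.

\begin{lemma}\label{L:semi}
The set $U_{\ge0}$ is a semigroup containing every $E(\gamma)$. If
$X\in U_{\ge0}$ and $\varepsilon>0$, then
$XE(\ell_\varepsilon)\in U_{>0}$.
\end{lemma}
\begin{proof}
By (B1), each $b\in\B$ has nonnegative coefficients and a nonnegative
coproduct. The coproduct contains $1\otimes b$, so
$b(XE(\ell_\varepsilon))\ge b(\ell_\varepsilon)>0$.
\end{proof}

\subsection{Unfolding to trees}
A colored forest is {\it admissible} if, for all $i$ and $j$, each vertex
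of color $i$ has at most $m_{ij}$ neighbors of color $j$. A tree $T$ is
itself a diagram, with its own cone $A^T_+$.

\begin{prop}\label{P:unfold}
If $T$ is an admissible tree, then replacing each vertex by its color
maps $A^T_+$ into $A_+$.
\end{prop}
\begin{proof}
We first treat cyclic covers. Give each arrow $h:i\to j$ of a quiver $Q$
an integer $d_h$. Let $\tilde Q$ have vertices $(i,n)$ and arrows
$(i,n)\to(j,n+d_h)$, for $n\in\Z$. We claim that forgetting $n$ maps
$A_+^{\tilde Q}$ into $A_+^Q$.

Fix a dimension vector of $\tilde Q$, that is, a finite-dimensional space
$\bigoplus V_{i,n}$. Let $\rho(z)$ act on $V_{i,n}$ by $z^n$, and let
$z\in\C^*$ act on $Z$ by $y_h\mapsto z^{-d_h}\rho(z)y_h\rho(z)^{-1}$. The
fixed space $Z^0$ is the representation space of $\tilde Q$. Let
$\iota:Z^+\to Z$ be the inclusion of the nonnegative weight spaces, and
let $\pi:Z^+\to Z^0$ be the projection.

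The fixed locus in $Z_\bi$ is the disjoint union of the varieties
$Z_\bj$, where $\bj$ runs over the lifts of $\bi$ with the given
dimension vector. The preimage of $Z^+$ in $Z_\bi$ is filtered by the
Bia{\l}ynicki-Birula strata, which are affine space bundles over the
$Z_\bj$. So $\pi_!\iota^*\cL_\bi$ is an iterated extension of shifts of
the $\cL_\bj$, all pure of weight zero. As in \cite[8.1.6, 9.2]{Lu2}, it
is their direct sum.

Hence $\pi_!\iota^*$ sends the sheaf of $b\in\B^Q$ to a sum of shifts of
the sheaves of elements $b'\in\B^{\tilde Q}$, with multiplicities
$n_{bb'}\ge0$. Counting the sheaf of $b'$ in $\pi_!\iota^*\cL_\bi$ in two
ways shows that $b'$ is mapped to $\sum_b n_{bb'}b$. This proves the
claim.

Now let $Q$ be our quiver. By admissibility, working outwards from a
root, we can map the edges of $T$ to arrows of $Q$ so that edges with a
common vertex go to different arrows. Replace $Q$ by the full subquiver
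on the image. If $Q$ has no cycle as an undirected multigraph, then
$T\to Q$ is an isomorphism and we are done.

Otherwise put $d_h=1$ on one arrow of a cycle and $d_h=0$ elsewhere. Lift
$T$ to $\tilde Q$, and replace $Q$ by the full subquiver of $\tilde Q$ on
the image. The chosen cycle has no closed lift. So the new quiver has
either more vertices, or as many vertices and fewer arrows. The number of
vertices never exceeds $|T|$, so the process stops.
\end{proof}

By a {\it heap} over a forest $T$ we mean a finite poset $P$ with a map
$P\to T$ such that:
\begin{enumerate}
\item elements over equal or adjacent vertices are comparable;
\item each covering relation lies over an edge;
\item between two elements over a vertex $v$ there are at least two
elements over neighbors of $v$.
\end{enumerate}
The linear extensions of $P$ form one commutation class. So (B2), (B3)
and Proposition \ref{P:unfold}, applied to each component of $T$, give
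the following.

\begin{cor}\label{C:heap}
If $P$ is a heap over an admissible forest, then $x_P\in A_+$.
\end{cor}

In particular this applies to an admissible forest with oriented edges,
viewed as a poset.

\subsection{Alternating words}
From now on the Cartan matrix is thick. A word is {\it alternating} if it
is a single letter, or if it alternates between two colors $i\sim j$.
Such words lie in $A_+$ by Corollary \ref{C:heap}.

\begin{lemma}\label{L:decay}
If $X\in U_{\ge0}$ and $i\sim j$, then $x_{(ij)^n}(X)\le x_{ij}(X)^n/n!$.
\end{lemma}
\begin{proof}
Let $\mathbf u$ be a word in $i,j$ containing none of $iii$, $jjj$,
$iijii$, $jjijj$ as consecutive letters. We claim that
$x_{\mathbf u}\in A_+$. Take the tensor product, over the maximal runs of
equal letters in $\mathbf u$, of the simple modules of the nil-Hecke
algebras. The polynomial generator $y_r$ acts by zero in a run of length
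one, and has square zero in a run of length two. Let the crossings
between different runs, and the idempotents of other words, act by zero.

Two relations of the quiver Hecke algebra need checking. At the boundary
between two runs we need $(y_r-y_{r+1})^{m_{ij}}=0$, which holds because
$m_{ij}\ge3$. When $u_r=u_{r+2}\ne u_{r+1}$, the braid relation requires
a homogeneous polynomial of degree $m_{ij}-1\ge2$ in
$y_r,y_{r+1},y_{r+2}$ to vanish. Two of these variables act by zero and
the third has square zero, so it does. The claim follows from (B2).

Every word in the shuffle product $x_{ij}\,x_{(ij)^n}$ is of this kind,
and $(ij)^{n+1}$ occurs at least $n+1$ times. Thus
$x_{ij}\,x_{(ij)^n}-(n+1)x_{(ij)^{n+1}}\in A_+$, and we conclude by
induction.
\end{proof}

\begin{remark}
This lemma is what excludes curls. In $GL_2(\R((t)))$ the product
$N(1,1)M(1,1)$ of a curl and a whirl \cite{LP} has determinant one and
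nonnegative minors. It has a pole, and it violates the estimate.
\end{remark}

\section{Arms and Bernstein bases}\label{S:arms}

In Sections \ref{S:arms}--\ref{S:forests} we fix $X\in U_{>0}$ and put
$L_i=x_i(X)$.

\subsection{Arms}
Let $F$ be an admissible oriented forest. A {\it slot} is a pair $(v,j)$,
where $v$ is a vertex of some color $i$ and $j\sim i$. An {\it arm} of
length $r\ge0$ in this slot is a chain of new vertices
$v_r<\dots<v_1<v_0=v$, where $v_1,v_2,\dots$ have colors $j,i,j,\dots$. A
list of slots, with repetitions allowed, is {\it free} if $F$ stays
admissible when arms are attached in all of them.

Let $V^{ij}$ be the vector space with basis $\phi_0,\phi_1,\dots$, where
$\phi_r$ stands for the arm of length $r$. Given a free list of $n$
slots, let $\ip{F;\phi_{r_1},\dots,\phi_{r_n}}$ be the value $x_{F'}(X)$,
where $F'$ is $F$ with these arms attached. Extend this multilinearly. A
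slot filled with $\phi_0$ may be omitted. The definition of $x_P$ gives
two rules.
\begin{itemize}
\item[(F1)] The bracket is multiplicative on disjoint unions.
\item[(F2)] The brackets for the two orientations of an edge add up to
the bracket with that edge deleted.
\end{itemize}
When $F$ is a single vertex with one or two slots, we write $\ip\psi$ or
$\ip{\psi,\psi'}$. Define $\cI:V^{ji}\to V^{ij}$ by
$\cI\phi_r=\phi_{r+1}$.

\subsection{Rectangles}
Fix $i\sim j$. For $r>d\ge-1$, let $M_{r,d}\in A$ be the word of colors
of $v_r,v_{r-1},\dots,v_{d+1}$. Put $M_{r,r}=1$, and $M_{r,d}=0$ for
$r<d$. Define functionals on $V^{ij}$ by $\ev_d(\phi_r)=M_{r,d}(X)$. Then
$\ev_{-1}=\ip{\,\cdot\,}$, and $\ev_d\circ\cI=\ev_{d-1}$ for $d\ge0$.

We recall the tableau formula for solid minors of $M$. Give each $v_r$
its own finite nonatomic measure $\mu_r$ on $[0,L]$. The iterated
integrals $M_{r,d}$ then form the ordered exponential of
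$\sum_rE_{r,r-1}\,d\mu_r$, where $E_{r,r-1}$ is a matrix unit. In the
$n$-th exterior power, $E_{r,r-1}$ moves a particle from position $r$ to
a vacant position $r-1$. The sequences of moves which shift $n$
consecutive particles by $n'$ steps are the linear extensions of an
$n\times n'$ rectangle $R$, which is a heap over the arm. So the
corresponding minor is $x_R$.

For $0\le k\le r\le N$, let $C_r$ be the minor of $M$ with rows
$\{k,\dots,N\}-\{r\}$ and columns $\{0,\dots,N-k-1\}$. Define
$$
\beta_{N,k}=\sum_{r=k}^N(-1)^{r-k}C_r(X)\,\phi_r .
$$
The minors $C_k$ and $C_N$ are rectangles, possibly empty. They are
positive at $X$ by Corollary \ref{C:heap}. Thus $\beta_{N,k}$ spans the
line of those $\psi\in{\rm span}(\phi_k,\dots,\phi_N)$ which satisfy
$\ev_d\psi=0$ for $0\le d<N-k$.

Let $R_{N,k}$ be the rectangle of the minor with rows $\{k,\dots,N\}$ and
columns $\{-1,\dots,N-k-1\}$. It has exactly one element over $v_0$, its
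{\it base}. For a path $\gamma$, write $\phi_r(s)$ for the value of
$M_{r,0}$ on $\gamma|_{[0,s]}$. Expand the minor along column $-1$. Since
$\mu_0$ is arbitrary, we get, for $d\gamma_i$-almost every $s$,
\begin{equation}\label{E:rect}
\sum_{r=k}^N(-1)^{r-k}C_r(\gamma)\,\phi_r(s)
=\int\prod_{u\ne{\rm base}}d\gamma_{c(u)}(s_u)\ \ge0 .
\end{equation}
The integral is over the order-preserving maps on $R_{N,k}$ which send
the base to $s$.

\begin{lemma}\label{L:pos}
For every free list of slots,
$\ip{F;\beta_{N_1,k_1},\dots,\beta_{N_n,k_n}}>0$.
\end{lemma}
\begin{proof}
For each slot, glue the corresponding rectangle to $F$ by identifying its
base with the vertex of the slot. The result $P$ is a heap over the
admissible forest obtained by attaching arms of lengths $N_1,\dots,N_n$.
Apply \eqref{E:rect} in each slot. By Lemma \ref{L:dense} this gives an
identity in $A$, whose value at $X$ says that the bracket equals
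$x_P(X)$. Now use Corollary \ref{C:heap}.
\end{proof}

\subsection{Bernstein bases}

\begin{prop}\label{P:bern}
There are positive multiples $B_{N,k}=B^{ij}_{N,k}$ of the $\beta_{N,k}$
with the following properties, where
$w^{ij}_{N,k}=\ip{B^{ij}_{N,k}}>0$.
\begin{enumerate}
\item $\sum_{k=0}^N B_{N,k}=\phi_0$.
\item $\cI B^{ji}_{N-1,k}=w^{ji}_{N-1,k}\sum_{l>k}B^{ij}_{N,l}$.
\item $B_{N,k}$ is a positive combination of $B_{N+1,k}$ and
$B_{N+1,k+1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $B_{0,0}=\phi_0$, and suppose that level $N-1$ has been constructed.
Its weights are positive by Lemma \ref{L:pos}. Put
$$
\Theta_0=\phi_0,\qquad
\Theta_k=\cI B^{ji}_{N-1,k-1}/w^{ji}_{N-1,k-1}\quad(1\le k\le N),\qquad
\Theta_{N+1}=0,
$$
and $B^{ij}_{N,k}=\Theta_k-\Theta_{k+1}$. Then (1) and (2) hold. For
$k\le N$, the element $\Theta_k$ lies in
${\rm span}(\phi_k,\dots,\phi_N)$ and has a positive coefficient of
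$\phi_k$. It satisfies $\ev_0\Theta_k=1$, and $\ev_d\Theta_k=0$ for
$1\le d\le N-k$. So $B_{N,k}$ is a positive multiple of $\beta_{N,k}$.

The elements of ${\rm span}(\phi_k,\dots,\phi_{N+1})$ killed by $\ev_d$
for $0\le d<N-k$ form a plane, with basis $B_{N+1,k},B_{N+1,k+1}$. Write
$B_{N,k}=\alpha B_{N+1,k}+\alpha'B_{N+1,k+1}$. The coefficient of
$\phi_k$ shows that $\alpha>0$. The coefficients of $\phi_{N+1}$ in the
two basis elements are nonzero with opposite signs, so $\alpha'>0$.
\end{proof}

\begin{example}
For $X=\exp(e_i+e_j)$, identify $\phi_r$ with $s^r/r!$. Then
$B_{N,k}=\binom Nk s^k(1-s)^{N-k}$ and $w_{N,k}=1/(N+1)$.
\end{example}

\section{The curve of an edge}\label{S:edge}

\subsection{Construction}
Fix $i\sim j$. Cut $[0,L_i]$ into consecutive intervals
$J^{ij}_{N,0},\dots,J^{ij}_{N,N}$ of lengths $w^{ij}_{N,l}$. For
$\psi=\sum_l\psi_lB_{N,l}$, let $[\psi]_N$ be the step function equal to
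$\psi_l$ on $J_{N,l}$. For $N\ge1$ put $\xi^{ij}_N=[\phi_1]_N$. By
Proposition \ref{P:bern}, its value on $J_{N,l}$ is
$\sum_{k<l}w^{ji}_{N-1,k}$. So $\xi^{ij}_N:[0,L_i]\to[0,L_j]$ is
nondecreasing, and
\begin{equation}\label{E:step}
\ip\psi=\int_0^{L_i}[\psi]_N,\qquad
[\cI\psi]_N(t)=\int_0^{\xi^{ij}_N(t)}[\psi]_{N-1}.
\end{equation}

\begin{lemma}\label{L:conv}
As $N\to\infty$, the functions $\xi_N^{ij}$ converge almost everywhere to
a nondecreasing function $\xi^{ij}$.
\end{lemma}
\begin{proof}
Write $B_{N,k}=\sum_lq_{kl}B_{N+1,l}$ with $q_{kl}\ge0$. Then
$\sum_kq_{kl}=1$ and $\sum_lq_{kl}w_{N+1,l}=w_{N,k}$. The $l$-th value of
$\xi_{N+1}$ is the average of the values of $\xi_N$ with weights
$q_{kl}$. By Jensen's inequality, $\int\xi_N^n$ is nonincreasing in $N$
for each $n\ge1$. So the distributions of the $\xi_N$ converge weakly.
For nondecreasing functions this implies convergence almost everywhere.
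\end{proof}

Iterating \eqref{E:step} and letting $N\to\infty$, we obtain for every
alternating word
\begin{equation}\label{E:alt}
x_{i_1\cdots i_n}(X)=\vol\Big\{t\in\prod_r[0,L_{i_r}]\ :\
t_r<\xi^{i_{r+1}i_r}(t_{r+1})\text{ for }1\le r<n\Big\}.
\end{equation}

\begin{lemma}\label{L:compl}
For almost every $(t,t')\in[0,L_i]\times[0,L_j]$, exactly one of the
inequalities $t'<\xi^{ij}(t)$ and $t<\xi^{ji}(t')$ holds. Moreover,
\begin{equation}\label{E:gram}
\ip{\phi_1,\phi_1}=\int_0^{L_i}\xi^{ij}(t)^2\,dt .
\end{equation}
\end{lemma}
\begin{proof}
Suppose both inequalities hold on a set of positive measure. Then both
hold at a point where the two functions are continuous, and hence on a
rectangle of some area $\delta>0$. By \eqref{E:alt},
$x_{(ij)^n}(X)\ge\delta^n$ for all $n$, contradicting Lemma
\ref{L:decay}. The two regions have areas $x_{ji}(X)$ and $x_{ij}(X)$,
which add up to $L_iL_j$. This proves the first claim.

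Now \eqref{E:alt} gives $x_{ji}(X)=\int\xi^{ij}$ and
$x_{jij}(X)=\int\xi^{ij}(L_j-\xi^{ij})$. Finally, $\ip{\phi_1,\phi_1}$ is
the value at $X$ of $2x_{jji}=x_jx_{ji}-x_{jij}$.
\end{proof}

\subsection{Positions determine the order}
Let $F$ have a free list of $n$ slots. Define a measure $\mu_F^N$ on a
product of $n$ intervals by spreading the mass
$\ip{F;B_{N,l_1},\dots,B_{N,l_n}}$ uniformly over
$J_{N,l_1}\times\dots\times J_{N,l_n}$. It is positive by Lemma
\ref{L:pos}.

\begin{lemma}\label{L:order}
Let $F$ be one edge $u<v$, with colors $j,i$ and slots $(u,i),(v,j)$.
Then $\mu_F^N\{(t',t):t'\ge\xi^{ij}(t)\}\to0$.
\end{lemma}
\begin{proof}
We omit the superscript $ij$. Let $G_N$ be the measure on $[0,L_i]^2$
which spreads $\ip{B_{N+1,r},B_{N,l}}>0$ uniformly over
$J_{N+1,r}\times J_{N,l}$. Both its marginals are Lebesgue measure. By
\eqref{E:gram},
$$
\int\big(\xi_{N+1}(t'')-\xi_N(t)\big)^2\,G_N(dt'',dt)
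=\int\xi_{N+1}^2+\int\xi_N^2-2\ip{\phi_1,\phi_1}\longrightarrow0 .
$$
The vertex $u$ together with its arm is a second arm at $v$. Hence
$$
\ip{F;B^{ji}_{N,k},B_{N,l}}=\ip{\cI B^{ji}_{N,k},B_{N,l}}
=w^{ji}_{N,k}\sum_{r>k}\ip{B_{N+1,r},B_{N,l}}.
$$
This says that $\mu_F^N$ is the $(t',t)$-marginal of
$\mathbf 1[t'<\xi_{N+1}(t'')]\,dt'\,G_N(dt'',dt)$. So the mass in
question is at most $\int|\xi_{N+1}(t'')-\xi(t)|\,dG_N$, which tends to
zero.
\end{proof}

\subsection{Uniqueness}
A path $\gamma$ {\it matches} $X$ if $x_\bi(\gamma)=x_\bi(X)$ for every
alternating word $\bi$. In particular it ends at $(L_i)_{i\in I}$.

\begin{lemma}\label{L:unique}
If $\gamma$ matches $X$ and $i\sim j$, then
$\gamma_j(s)=\xi^{ij}(\gamma_i(s))$ for $d\gamma_i$-almost every $s$. So
the projection of $\gamma$ to the $(i,j)$-plane is determined by $X$.
\end{lemma}
\begin{proof}
Substitute the functions $\phi_r(s)$ into $B_{N,l}$. The minors $C_r$ are
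polynomials in alternating words, so $B_{N,l}(s)\ge0$ by \eqref{E:rect}.
Let $z_l$ be the value of $\xi_N$ on $J_{N,l}$. We have
$$
\sum_lB_{N,l}(s)=1,\qquad\sum_lz_lB_{N,l}(s)=\gamma_j(s),\qquad
\int B_{N,l}\,d\gamma_i=w_{N,l}.
$$
Also $\int\gamma_j^2\,d\gamma_i=(x_jx_{ji}-x_{jij})(\gamma)
=\ip{\phi_1,\phi_1}$. Therefore
$$
\sum_l\int B_{N,l}(s)\,(z_l-\gamma_j(s))^2\,d\gamma_i(s)
=\int\xi_N^2-\ip{\phi_1,\phi_1}\longrightarrow0 .
$$
So $\gamma_j$ under $d\gamma_i$ has the same distribution as $\xi^{ij}$
under Lebesgue measure. Both are nondecreasing functions of
$t=\gamma_i(s)$, so they agree almost everywhere.
\end{proof}

\begin{remark}
That a monotone plane curve is determined by its alternating integrals is
a form of Krein's uniqueness theorem for strings \cite{KaKr}.
\end{remark}

\section{Forests}\label{S:forests}

\subsection{An integral formula}
An admissible oriented forest is {\it roomy} if, whenever $i\sim j$, each
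vertex of color $i$ has fewer than $m_{ij}$ neighbors of color $j$. Then
the list of all its slots, each taken once, is free, and we always use
this list. A forest is {\it good} if it is obtained from a roomy one by
attaching arms of length $0$ or $1$ in these slots.

Let $\Omega_i$ be the cube $[0,L_i]^{\{j\,:\,j\sim i\}}$, with
coordinates $\omega(j)$. Let $\nu_i^N$ be the measure $\mu^N_F$ of a
single vertex of color $i$. It lives on $\Omega_i$, has mass $L_i$, and
each of its marginals is Lebesgue measure. Pass to a subsequence along
which every $\nu_i^N$ converges weakly, to $\nu_i$ say. We write $\nu^N$
and $\nu$ for the resulting measures on $\Omega=\bigsqcup_i\Omega_i$ and
on its powers.

For $\omega'\in\Omega_j$ and $\omega\in\Omega_i$, put
$K(\omega',\omega)=1$ if $i\sim j$ and
$\omega'(i)<\xi^{ij}(\omega(j))$, and $K(\omega',\omega)=0$ otherwise. By
Lemma \ref{L:compl}, when $i\sim j$ we have
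\begin{equation}\label{E:tour}
K(\omega',\omega)+K(\omega,\omega')=1
\end{equation}
almost everywhere, for $\nu^N$ and for $\nu$. Also, $K$ is continuous
outside a $\nu$-null set. For an oriented forest $F$, let $K_F$ be the
product of $K(\omega_u,\omega_v)$ over its edges $u<v$. It is a function
on $\prod_v\Omega_{c(v)}$.

\begin{lemma}\label{L:TV}
If $F$ is roomy, then $\mu_F^N-K_F\,\nu^N\to0$ in total variation. If $F$
is good, then $x_F(X)=\int K_F\,d\nu$.
\end{lemma}
\begin{proof}
Let $F$ be roomy. By (F1) and (F2), the sum of $\mu^N_{F'}$ over all
orientations $F'$ of $F$ is $\nu^N$. Now sum only over the orientations
which agree with $F$ on a given edge $u<v$. We get the measure of the
forest with this edge alone. Its marginal in the two coordinates
occurring in $K(\omega_u,\omega_v)$ is a fixed multiple of the measure in
Lemma \ref{L:order}. All summands are positive, so
$\mu_F^N\{K_F=0\}\to0$. The same holds for every $F'$. By \eqref{E:tour}
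we have $\sum_{F'}K_{F'}=1$ almost everywhere. Hence
$$
\mu^N_F-K_F\nu^N=(1-K_F)\mu^N_F-\sum_{F'\ne F}K_F\,\mu^N_{F'}
\longrightarrow0 .
$$

Attach arms of length one in a set $S$ of slots. The value at $X$ of the
resulting forest is
$\int\prod_{(v,j)\in S}\xi_N^{c(v)j}(\omega_v(j))\,d\mu_F^N$, for every
$N\ge1$. By the first part, Lemma \ref{L:conv} and weak convergence, it
equals
$$
\int K_F\prod_{(v,j)\in S}\xi^{c(v)j}(\omega_v(j))\,d\nu .
$$
It remains to note that
$\xi^{ij}(\omega(j))=\int K(\omega',\omega)\,d\nu_j(\omega')$.
\end{proof}

\subsection{There are no cycles}

\begin{lemma}\label{L:cycle}
For every $n\ge2$,
$$
\int K(\omega_1,\omega_2)K(\omega_2,\omega_3)\cdots
K(\omega_n,\omega_1)\,d\nu=0 .
$$
\end{lemma}
\begin{proof}
For $n=2$ this is \eqref{E:tour}. Let $n\ge3$, and fix colors
$i_1\sim i_2\sim\dots\sim i_n\sim i_1$ on the vertices of an oriented
cycle. Each proper subset $S$ of the edges gives a forest $F_S$. It is
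roomy, because its vertices have at most two neighbors. For distinct real
numbers $s_r$, indexed by $r\in\Z/n\Z$,
$$
\sum_{S}(-1)^{|S|}\prod_{r\in S}\mathbf 1[s_r<s_{r+1}]
=\prod_r\mathbf 1[s_r>s_{r+1}]-(-1)^n\prod_r\mathbf 1[s_r<s_{r+1}]=0 .
$$
So $\sum_S(-1)^{|S|}x_{F_S}$ vanishes on every path, and the same is true
after any fixed arms are attached. By Lemma \ref{L:dense} these sums
vanish in $A$. Hence $\sum_S(-1)^{|S|}\mu^N_{F_S}=0$. Lemma \ref{L:TV}
and \eqref{E:tour} now give
$$
\int\Big|\prod_rK(\omega_{r+1},\omega_r)
-(-1)^n\prod_rK(\omega_r,\omega_{r+1})\Big|\,d\nu^N\longrightarrow0 .
$$
Almost everywhere, at most one of the two products is nonzero. So the
integral of each tends to zero, and we pass to the weak limit.
\end{proof}

\begin{lemma}\label{L:time}
There is a measurable $\tau:\Omega\to\R$ such that
$\tau(\omega)<\tau(\omega')$ for almost every pair with
$K(\omega,\omega')=1$.
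\end{lemma}
\begin{proof}
Let $H=\sum_{n\ge1}K^n$, with values in $[0,\infty]$, where the powers
are compositions of kernels with respect to $\nu$. Put
$$
S(\omega)=\{\omega_0:H(\omega_0,\omega)>0\},\qquad
\tau(\omega)=\nu(S(\omega)).
$$
We have $\int H(\omega_0,\omega)K(\omega,\omega')\,d\nu(\omega)\le
H(\omega_0,\omega')$. By Fubini's theorem,
$S(\omega)\subset S(\omega')$ up to a null set, for almost every pair
with $K(\omega,\omega')=1$.

Let $W$ be the set of such pairs for which the two sets agree up to a
null set, and suppose that $W$ has positive measure. By the
Cauchy--Schwarz inequality, so does the set of triples with
$(\omega_1,\omega')\in W$ and $(\omega_2,\omega')\in W$. For these
triples $\omega_1,\omega_2\in S(\omega')$. So almost all of them satisfy
$\omega_1\in S(\omega_2)$ and $\omega_2\in S(\omega_1)$. Then
$\int H(\omega_1,\omega_2)H(\omega_2,\omega_1)\,d\nu>0$, contradicting
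Lemma \ref{L:cycle}.
\end{proof}

\subsection{The path}

\begin{theorem}\label{T:forest}
Every $X\in U_{>0}$ is matched by some path. If $\gamma$ matches $X$,
then $x_F(\gamma)=x_F(X)$ for every good forest $F$.
\end{theorem}
\begin{proof}
Give $\Omega\times[0,1]$ the product of $\nu$ and Lebesgue measure. Order
it by $\tau$, breaking ties by the second coordinate. Send each point to
the measure of the set of smaller points. This map carries our measure to
Lebesgue measure on $[0,\sum_iL_i]$. Define a path $\gamma^0$ by letting
$d\gamma_i^0$ be the image of the measure on $\Omega_i\times[0,1]$.

By Lemma \ref{L:time} and \eqref{E:tour}, two points of adjacent colors
are almost always placed in the order prescribed by $K$. So
$x_F(\gamma^0)=\int K_F\,d\nu=x_F(X)$ for good $F$, by Lemma \ref{L:TV}.
Alternating words are good forests, so $\gamma^0$ matches $X$.

Now let $\gamma$ be any matching path, and substitute
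$t_v=\gamma_{c(v)}(s_v)$. By Lemma \ref{L:unique}, $x_F(\gamma)$ is the
volume of the set where $t_u<\xi^{c(v)c(u)}(t_v)$ for all edges $u<v$.
This volume does not depend on $\gamma$.
\end{proof}

\section{Dressing and the classification}\label{S:dress}

\subsection{Dressing}
Fix $j\in I$ and $a\ge0$. For a path $\gamma$, define a path $\gamma^a$
by
$$
d\gamma_i^a=(1+a\gamma_j)^{-a_{ji}}\,d\gamma_i\qquad(i\in I).
$$
Then $\gamma_j^a=\gamma_j/(1+a\gamma_j)$ and
$(\gamma^a)^{a'}=\gamma^{a+a'}$.

\begin{lemma}\label{L:dress}
For each $f\in A$ there is a unique $\theta f\in A[(1+ax_j)^{-1}]$ with
$(\theta f)(\gamma)=f(\gamma^a)$ for all paths. For $f\in A_\lambda$,
\begin{equation}\label{E:dress}
(1+ax_j)^{\lambda_j}\,\theta f=\exp(aD_j)f .
\end{equation}
If $X\in U_{>0}$, then $f\mapsto(\theta f)(X)$ is a point
$X^a\in U_{>0}$.
\end{lemma}
\begin{proof}
Put $g_f(a)=(1+ax_j(\gamma))^{\lambda_j}f(\gamma^a)$. Multiplying the
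integrand of an iterated integral by $\gamma_j(s_r)$ inserts a letter $j$
in all positions before the $r$-th letter. So $g_f'(0)=(D_jf)(\gamma)$.
The semigroup law and the identity
$$
(1+ax_j(\gamma))(1+a'x_j(\gamma^a))=1+(a+a')x_j(\gamma)
$$
then give $g_f'=g_{D_jf}$. Since $D_j$ is locally nilpotent on
$A_\lambda$, we obtain existence and \eqref{E:dress}.

Uniqueness follows from Lemma \ref{L:dense}, and it shows that $\theta$
is an algebra homomorphism. For $b\in\B\cap A_\lambda$, fact (B4) gives
$b(X^a)\ge(1+ax_j(X))^{-\lambda_j}b(X)>0$.
\end{proof}

\begin{lemma}\label{L:stable}
If $\gamma$ matches $X\in U_{>0}$, then $\gamma^a$ matches $X^a$.
\end{lemma}
\begin{proof}
Let $\bi=i_1\cdots i_n$ be alternating, and let $\eta$ be any path. In
$x_\bi(\eta^a)$, integrate each letter $j$ between the times $s<s'$ of
its neighbors, using $0$ or $L$ for a missing neighbor. This gives
$$
\int_s^{s'}\frac{d\eta_j}{(1+a\eta_j)^2}
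=\frac{\eta_j(s')-\eta_j(s)}{(1+a\eta_j(s))(1+a\eta_j(s'))}.
$$
Let $d_r$ be the number of letters $j$ next to position $r$. Let
$\epsilon=1$ if $i_n=j$, and $\epsilon=0$ otherwise. We obtain
$$
(1+ax_j(\eta))^{\epsilon}\,x_\bi(\eta^a)=\int_{s_1<\dots<s_n}
\ \prod_{r:\,i_r\ne j}(1+a\eta_j(s_r))^{m_{ji_r}-d_r}
\prod_rd\eta_{i_r}(s_r).
$$
Expand the product. A factor $\eta_j(s_r)$ attaches a leaf of color $j$
below the $r$-th letter. That letter then has at most $m_{ji_r}$
neighbors of color $j$. If it has exactly $m_{ji_r}>0$ of them, then at
least one is a new leaf, since $d_r\le2$. So every forest which occurs is
good.

Thus $(1+ax_j)^\epsilon\,\theta x_\bi$ is a linear combination of good
forests. By Theorem \ref{T:forest}, it takes the same value on $X$ and on
$\gamma$.
\end{proof}

\begin{prop}\label{P:match}
If $\gamma$ matches $X\in U_{>0}$, then $X=E(\gamma)$.
\end{prop}
\begin{proof}
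Fix $\lambda$. Let $W$ be the space of $f\in A_\lambda$ such that
$f(X)=f(\gamma)$ for {\it all} matching pairs. It contains $1$. If
$f\in W$, then $f(X^a)=f(\gamma^a)$ for all $a\ge0$, by Lemma
\ref{L:stable}. By \eqref{E:dress}, $\exp(aD_j)f$ has the same value on
$X$ and on $\gamma$. The coefficient of $a$ shows that $D_jf\in W$. As
$j$ is arbitrary, $W=A_\lambda$. The spaces $A_\lambda$ exhaust $A$.
\end{proof}

\subsection{The classification}
To topologize paths, parametrize them by length, extend them by constants
to $[0,\infty)$, and use uniform convergence. Equivalence classes carry
the quotient topology, and $U$ carries the topology of pointwise
convergence on $A$.

\begin{theorem}\label{T:main}
Let the Cartan matrix be symmetric and thick. Then $U_{\ge0}$ is the set
of all $E(\gamma)$. For two paths $\gamma,\gamma'$ the following
conditions are equivalent:
\begin{enumerate}
\item $E(\gamma)=E(\gamma')$;
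\item $x_\bi(\gamma)=x_\bi(\gamma')$ for every alternating word $\bi$;
\item $\gamma$ and $\gamma'$ are equivalent.
\end{enumerate}
The resulting bijection from classes of paths to $U_{\ge0}$ is a
homeomorphism.
\end{theorem}
\begin{proof}
Paths of bounded length form a compact set by the Arzel\`a--Ascoli
theorem, and iterated integrals are continuous on this set. The length of
$\gamma$ is $\sum_ix_i(\gamma)$. So $E$ is continuous and proper, and its
image is closed. The image contains $U_{>0}$ by Theorem \ref{T:forest}
and Proposition \ref{P:match}. By Lemma \ref{L:semi}, it equals
$U_{\ge0}$.

Clearly each of (1) and (3) implies (2). Assume (2), and append the
segment $\ell_1$ to both paths. Prefixes and suffixes of alternating
words are alternating. So both new paths match
$E(\gamma)E(\ell_1)\in U_{>0}$. They have the same ordered exponential by
Proposition \ref{P:match}, and they are equivalent by Lemma
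\ref{L:unique}. Removing $\ell_1$ gives (1) and (3).

Finally, $E$ is continuous and closed, so the induced bijection is a
homeomorphism.
\end{proof}

The alternating words in $i,j$ are the entries of the infinite periodic
matrix \cite{LP} of the corresponding loop in $GL_2(\R((t)))$. So the
implication from (2) to (1) is the second theorem of the introduction.

\begin{example}
Suppose all $m_{ij}$ with $i\ne j$ are at least $3$. Then equivalent
paths coincide. Indeed, if all plane projections of a point $z$ lie on
those of $\gamma$, the intervals $\{s:\gamma_i(s)=z_i\}$ meet pairwise.
Hence they have a common point, and $z$ lies on $\gamma$. So every
factorization of $E(\gamma)$ within $U_{\ge0}$ comes from cutting
$\gamma$.
\end{example}

\section{Harmonic functions}\label{S:harm}

Let $p=\sum_ix_i$ and write $pb=\sum_{b'}\kappa(b,b')\,b'$. By (B2),
$\kappa(b,b')$ is the multiplicity of the simple module $b'$ in the
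modules induced from $b$ and one further letter. A {\it harmonic
function} is a map $\varphi:\B\to\R_{\ge0}$ with $\varphi(1)=1$ and
$\varphi(b)=\sum_{b'}\kappa(b,b')\varphi(b')$. We extend it linearly to
$A$.

Every simple module is a quotient of a module induced from one-letter
modules. So every $b$ of degree $n$ occurs in $p^n$. In this situation
the ring theorem of Kerov and Vershik (see \cite{BO}) says that a
harmonic function is extreme exactly when it is multiplicative. It also
says that every harmonic function is a unique mixture of extreme ones.
The multiplicative ones are the points $X\in U_{\ge0}$ with $p(X)=1$, so
Theorem \ref{T:main} gives the following.

\begin{theorem}\label{T:harm}
The extreme harmonic functions are the functions $b\mapsto b(\gamma)$,
for paths $\gamma$ of length one. Every harmonic function is the integral
of these against a unique probability measure on the equivalence classes
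of such paths.
\end{theorem}

As a consequence we obtain an analogue of P\'olya's theorem on positive
forms. It says when a virtual module becomes an actual module, containing
every simple module, after enough inductions.

\begin{cor}
Let $f\in A$ be homogeneous of degree $k$. Then $f$ is positive on all
paths of length one if and only if, for all large $n$, every $b\in\B$ of
degree $n$ has a positive coefficient in $p^{n-k}f$.
\end{cor}
\begin{proof}
The ``if'' direction is clear. Write $[g:b]$ for the coefficient of $b$
in $g$. Suppose that $[p^{n-k}f:b_n]\le0$ for infinitely many $n$, with
$b_n$ of degree $n$. For $g$ of degree $d\le n$ put
$$
\varphi_n(g)=[p^{n-d}g:b_n]\,/\,[p^n:b_n].
$$
We have $0\le\varphi_n(b)\le1$ for $b\in\B$. So a subsequence converges
to a harmonic function $\varphi$, and $\varphi(f)\le0$. By Theorem
\ref{T:harm}, $f(\gamma)\le0$ for some path of length one.
\end{proof}

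\section{Some open problems}\label{S:prob}

\noindent{\sc From Section \ref{S:tnn}.}
\begin{problem}
Classify $U_{\ge0}$ when double bonds are allowed. Lemma \ref{L:decay} is
then unavailable, and products of whirls and curls have to be taken into
account.
\end{problem}

\medskip\noindent{\sc From Section \ref{S:dress}.}
\begin{question}
Is $E$ onto $U_{\ge0}$ for indefinite diagrams with simple bonds, such as
$E_{10}$? The braid relations show that the path cannot be unique there.
\end{question}

\medskip\noindent{\sc From Section \ref{S:harm}.}
\begin{problem}
A path $\gamma$ of length one defines a random simple module of degree
$n$, with law $[p^n:b]\,b(\gamma)$. Describe its shape as $n\to\infty$,
as Vershik and Kerov \cite{VK} did for Young diagrams.
\end{problem}

\end{document}
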